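\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathscr F}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\St}{\mathcal S}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathsf H}
\newcommand{\MM}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\oX}{\overline X}
\newcommand{\lto}{\rightsquigarrow}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

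\title{Controllability of gravity water waves driven by\\ finite-dimensional and submerged forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove small-time global approximate controllability of the incompressible Euler equations with a free surface, under gravity and without surface tension, in two and three dimensions. The control is a body force supported in an arbitrary submerged open set. It takes values in a fixed space of dimension at most $15$ in the planar case and $37$ in the spatial case. The data may be large, the flow may be rotational, and the surface may overhang. The initial state is assumed to be Gevrey of order less than two near the surface. Starting from a potential flow, for instance from rest, the surface can moreover be made to follow any prescribed volume-preserving motion, over any time interval and up to any error in $C^k$.

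This answers a free-surface version of a question by Agrachev, whose Boussinesq version was answered by Rissel. The surface never meets the control region. We steer it through the radiation pressure of short pulses, and we show that this pressure can approximate any profile.
\end{abstract}

\noindent{\bf MSC2020}: 35Q31, 35R35, 76B15, 76B75, 93B05.\\
{\bf Keywords}: water waves, free-boundary Euler equations, approximate controllability, finite-dimensional controls, physically localized controls.

\tableofcontents

\section{Introduction}

Let $d\in\{2,3\}$, $\T^{d-1}=\R^{d-1}/2\pi\mathbb Z^{d-1}$, and $\Pi=\T^{d-1}\times(0,\infty)$. Let $\omega\neq\emptyset$ be an open set with compact closure in $\Pi$. We consider a layer $\Omega(t)\subset\Pi$ of ideal fluid between the bottom $B=\T^{d-1}\times\{0\}$ and a free surface $\Sigma(t)$ with outer unit normal $n$. The velocity $u$ and the pressure $p$ obey
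\begin{equation}\label{eq:euler}
\begin{gathered}
\partial_tu+(u\cdot\nabla)u+\nabla p=-ge_d+f,\qquad \dv u=0\quad\text{in }\Omega(t),\\
p=0\ \text{ on }\Sigma(t),\qquad u_d=0\ \text{ on }B,\\
\Sigma(t)\text{ moves with normal velocity }u\cdot n .
\end{gathered}
\end{equation}
Here $g\geq0$ is the acceleration of gravity and $f$ is the control. We ask which waves can be produced by finitely many actuators placed under water. Thus the force must have the form
\begin{equation}\label{eq:form}
f(x,t)=a_1(t)f_1(x)+\dots+a_N(t)f_N(x),\qquad\supp f_i\subset\omega,
\end{equation}
with profiles $f_i$ chosen once and for all. Only the amplitudes $a_i$ may depend on the data and on the required accuracy.

Agrachev \cite[Section 7]{Ag} asked whether forces of this type approximately control the Navier--Stokes equations on the torus. Rissel \cite{Ri} proved such a result for the planar Boussinesq system, with a force and a heat source of the form \eqref{eq:form}. His proof carries every fluid particle through $\omega$. For \eqref{eq:euler} there are two new obstacles. First, the particles of the free surface remain on it and never enter $\omega$. Second, large controls violate the Taylor sign condition $-\partial_np>0$, on which the Cauchy theory in Sobolev spaces rests. To our knowledge, no controllability theorem has been published for the nonlinear system \eqref{eq:euler}, even for small potential flows and localized controls of infinite dimension.

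\subsection*{Notation}

\paragraph{Domains.} Let $M=\T^{d-1}\times(0,1)$, with points $\alpha=(\alpha',\alpha_d)$ and top $S=\T^{d-1}\times\{1\}$. A \emph{configuration} is a $C^1$ embedding $X\colon\overline M\to\overline\Pi$ such that $X(B)=B$ and $X-\mathrm{id}$ is a periodic $\R^d$-valued function. It need not preserve volume. A \emph{fluid domain} is a set $\Omega=X(M)$ with $X$ smooth, and its free surface is $\Sigma=X(S)$.

A \emph{deformation} is a family of fluid domains $\Omega_\tau=X_\tau(M)$, $\tau\in[0,1]$, with $X_\tau(\alpha)$ smooth in $(\tau,\alpha)$, such that all $\Omega_\tau$ have the same volume and contain $\overline\omega$. Their free surfaces are denoted by $\Sigma_\tau$. For example, two graphs of equal mean height that lie above $\overline\omega$ are joined by a deformation, namely by linear interpolation. We write $\dist_k(\Sigma,\Sigma')<\eps$ if $\Sigma$ is the normal graph over $\Sigma'$ of a function of $C^k$ norm less than $\eps$.

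\paragraph{States.} A \emph{velocity field} on $\Omega$ is a divergence-free $u\in C^\infty(\overline\Omega;\R^d)$ tangent to $B$. Target velocity fields are tacitly extended to smooth functions on $\overline\Pi$. A function is Gevrey of order $\kappa_0\geq1$ if its derivatives of order $j$ are bounded by $C^{j+1}j!^{\kappa_0}$. We call $(\Omega,u)$ a \emph{Gevrey state} if $\Omega=X(M)$ for a smooth configuration $X$ such that $X$ and $u\circ X$ are Gevrey of some order $\kappa_0<2$ in a neighborhood of $S$ in $\overline M$. The rest state is a Gevrey state. So is any analytic graph with a velocity field that is analytic near the surface.

\subsection{Main results}

\begin{thrm}\label{thm:main}
There is a space $\F\subset C_c^\infty(\omega;\R^d)$, of dimension at most $15$ if $d=2$ and at most $37$ if $d=3$, with the following property. Let $g\geq0$, $k\in\mathbb N$, and $\eps>0$. Let $(\Omega_\tau)_{\tau\in[0,1]}$ be a deformation, $(\Omega_0,u_0)$ a Gevrey state, and $u_1$ a velocity field on $\Omega_1$. Then for every sufficiently small $T>0$ there are $f\in C_c^\infty((0,T);\F)$ and a classical solution of \eqref{eq:euler} on $[0,T]$, issued from $(\Omega_0,u_0)$, such that
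\[
\dist_k(\Sigma(T),\Sigma_1)<\eps,\qquad \|u(\cdot,T)-u_1\|_{L^2(\Omega(T))}<\eps .
\]
\end{thrm}

The solution is unique in the Gevrey class of Section~\ref{sec:cauchy}. For the classical water wave problem, where the flow is potential, more is true. The control time is arbitrary, the velocity is controlled in $C^k$, and the whole motion of the surface can be prescribed.

\begin{thrm}\label{thm:track}
In the setting of Theorem~\ref{thm:main}, with the same space $\F$, assume that $u_i=\nabla\phi_i+F_i$ with $\phi_i\in C^\infty(\overline{\Omega_i})$ and $F_i\in C_c^\infty(\Omega_i;\R^d)$ for $i\in\{0,1\}$. Then for every $T>0$ there are $f\in C_c^\infty((0,T);\F)$ and a classical solution of \eqref{eq:euler} on $[0,T]$, issued from $(\Omega_0,u_0)$, such that
\[
\dist_k(\Sigma(t),\Sigma_{t/T})<\eps\ \text{ for all }t\in[0,T],\qquad \|u(\cdot,T)-u_1\|_{C^k(\Omega(T))}<\eps .
\]
\end{thrm}

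In particular, a fixed finite set of actuators in a small ball near the bottom can turn still water into a good approximation of a given overhanging wave, in any time.

\begin{rmrk}
The $L^2$ norm in Theorem~\ref{thm:main} cannot be replaced by the uniform norm. For instance, when $d=2$ the circulation $\int_Bu\cdot e_1\,dx_1$ is conserved under all forces supported in $\omega$.
\end{rmrk}

\begin{rmrk}\label{rem:taylor}
Theorem~\ref{thm:track} fails within the class of solutions that satisfy the Taylor sign condition. Indeed, a surface particle has acceleration $-ge_d-(\partial_np)n$. If the surface is a graph and $-\partial_np\geq0$, the vertical acceleration is at least $-g$. Starting from rest with $g>0$, a trough of depth $D$ then needs time at least $\sqrt{2D/g}$. Fast control must therefore pass through the Rayleigh--Taylor regime. There the problem is ill-posed in Sobolev spaces \cite{Eb}, and linear waves of frequency $\xi$ grow like $\exp(ct|\xi|^{1/2})$. This is the reason for assuming Gevrey regularity of order less than two. We make no claim for initial states that are merely smooth.
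\end{rmrk}

\subsection{Description of the approach}

We work in Lagrangian variables. There \eqref{eq:euler} is an equation of second order in time that loses one derivative, and only along the surface. In Gevrey classes of order less than two it can therefore be solved by Picard iteration, whatever the sign of $\partial_np$ (Section~\ref{sec:cauchy}). We then enlarge, in three steps, the set of velocity jumps that the controls can produce in an arbitrarily short time.

1) A pulse of velocity $\eps^{-1}\zeta$ and duration $\eps^2$ acts like the impulsive force $-(\zeta\cdot\nabla)\zeta$. By adding a locally constant field to $\zeta$, one can differentiate an available profile. We show that there are $d+1$ functions supported in a cube $Q\subset\omega$ whose derivatives span a dense space. This yields all impulsive forces supported in $Q$ (Section~\ref{sec:local}).

2) An impulsive force in $Q$ that is not divergence-free sets the whole fluid in motion, with a velocity $w$ that is normal to the surface. We apply it with strength $\eps^{-1}$, wait for a time $\eps^2$, and withdraw it. The surface moves by $O(\eps)$. By Bernoulli's law, however, the velocity potential on the surface gains $\frac12|w|^2+o(1)$. A Runge-type theorem shows that $w\cdot n$ can be close to any function of zero flux. Hence every impulsive pressure on the entire surface is available (Section~\ref{sec:surface}).

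3) With these two kinds of impulses, the fluid can follow motions that are potential outside $Q$. We use such motions to deform the surface and to carry interior particles to $Q$ and back (Section~\ref{sec:conclusion}).

\subsection{Representation of \texorpdfstring{$\F$}{the control space}}\label{sec:F}

Fix a small open cube $Q$ whose closure lies in a ball contained in $\omega$. The space $\F$ is spanned by the following fields.
\begin{itemize}
\item The fields $\zeta_i$ and $(\zeta_i\cdot\nabla)\zeta_i$ for $1\leq i\leq d^2+d-1$. Here the $\zeta_i\in C_c^\infty(\omega;\R^d)$ are divergence-free and coincide near $\overline Q$ with a basis of the divergence-free affine fields. They are obtained by cutting off stream functions or vector potentials.
\item The fields $\partial_lh_i\,e_j-\partial_jh_i\,e_l$ for $0\leq i\leq d$ and $1\leq j<l\leq d$, where $h_0,\dots,h_d$ are given by Lemma~\ref{lem:cyclic}.
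\item The fields $h\,e_j$ for $1\leq j\leq d$, where $h\in C_c^\infty(Q)$ has integral one.
\end{itemize}
These are $10+3+2=15$ fields if $d=2$, and $22+12+3=37$ fields if $d=3$. The functions $h_i$ come from Baire's theorem, and all other ingredients are explicit.

\subsection{Literature}

With surface tension, Alazard, Baldi, and Han-Kwan \cite{ABH} proved exact controllability of small planar potential waves by a pressure applied on part of the surface. Zhu \cite{Zh} treated higher dimensions under the geometric control condition. Haus and Pasquali \cite{HP} allowed a variable bottom or constant vorticity, and Wan and Yang \cite{WY} considered hydroelastic waves. These results concern small data and controls of infinite dimension. They use the fact that the group velocity tends to infinity at high frequencies, whereas for gravity waves it tends to zero. For nonlinear gravity waves, Alazard obtained observability and damping estimates \cite{Al1,Al2}. Control and stabilization of linearized gravity waves are studied in \cite{RR,Mo,STW,FL}. For the Cauchy problem we refer to \cite{Wu,Li} in Sobolev spaces and to \cite{KN,ABZ} in analytic classes.

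Several ideas used below are due to others. Generating new directions through the quadratic term is the method of Agrachev and Sarychev \cite{AS}. We use it in the form of a short-time scaling limit, as in \cite{NR,Ri}. For mechanical systems the resulting directions are the symmetric products of Lewis and Murray \cite{LM}. Carrying particles through the control region by fast potential flows is Coron's return method \cite{Co,Gl}. Moving a surface by harmonic fields goes back to Glass and Horsin \cite{GH}, and the duality between Runge approximation and unique continuation to Lax \cite{La} and Malgrange. Section~\ref{sec:cauchy} combines the Lagrangian viewpoint of Ebin and Marsden \cite{EM} with an iteration in a scale of spaces in the manner of Ovsyannikov \cite{Ov}. Anisotropic Gevrey classes in Lagrangian variables appear in \cite{CKV}.

\section{The Cauchy problem without the Taylor sign condition}\label{sec:cauchy}

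We fix an integer $s\geq k+5$ and a number $\kappa\in(\kappa_0,2)$, where $\kappa_0\geq1$ is the Gevrey order of the initial state.

\subsection{Gevrey regularity along the surface}

Let $\chi\in C^\infty([0,1];[0,1])$ be nondecreasing, zero near $0$, and one near $1$. The set $\T^{d-1}\times\supp\chi$ is called the \emph{collar}. It will be chosen in Section~\ref{sec:conclusion}. The relabelings
\[
R_y(\alpha)=(\alpha'+\chi(\alpha_d)y,\ \alpha_d),\qquad y\in\R^{d-1},
\]
act by pull-back on functions and forms on $M$, and by translation on functions on $S$. On all Banach spaces used below this action is strongly continuous. We denote its commuting generators by $L_1,\dots,L_{d-1}$, so that $L_j=\chi\partial_j$ on functions. For such a space $\mathsf B$ and $r,\rho>0$, set
\[
\|U\|_r=\sum_{\beta\in\mathbb N_0^{d-1}}\frac{r^{|\beta|}}{|\beta|!^\kappa}\|L^\beta U\|_{\mathsf B},\qquad
G_\rho(\mathsf B)=\{U:\ \|U\|_r<\infty\text{ for all }r<\rho\}.
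\]
Then $G_\rho(\mathsf B)$ is a Fr\'echet space. For a configuration $X$, the term with $\beta=0$ is understood as the norm of $X-\mathrm{id}$. Bounding $(r/r')^j(j+1)^\kappa$ uniformly in $j$ gives
\begin{equation}\label{eq:loss}
\|L_iU\|_r\leq C(r'-r)^{-\kappa}\|U\|_{r'}
\end{equation}
for $r<r'$ in a compact subset of $(0,\infty)$. In particular, the space $G_\rho(S):=G_\rho(H^\sigma(S))$ does not depend on $\sigma\in\R$.

We call a second cutoff $\widetilde\chi$ \emph{thinner} if $\chi=1$ on $\supp\widetilde\chi$. Then $\widetilde L^\beta=\widetilde\chi^{|\beta|}L^\beta$ on functions, and $\|\widetilde\chi^j\|_{C^s}\leq Cj^s$ for $j\geq1$. Hence an element of $G_\rho(H^s(M))$ belongs to the corresponding space for every thinner collar.

\begin{lmm}\label{lem:comp}
Let $O\subset\mathsf B$ be open and convex, and let $F\colon O\to\mathsf B'$ satisfy $\|D^jF\|\leq C_0^{j+1}j!$ on $O$ for all $j\geq0$. Assume that $F(R_y^*U)=R_y^*F(U)$ for small $y$ whenever $U\in O$ and $\|U\|_r<\infty$. If $U,U'\in O$ and $\|U\|_r,\|U'\|_r\leq\Lambda$, then
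\[
\|F(U)\|_r\leq C,\qquad\|F(U)-F(U')\|_r\leq C\|U-U'\|_r ,
\]
where $C$ depends only on $C_0$, $\kappa$, and $\Lambda$.
\end{lmm}

\begin{proof}
Write $U_\beta=L^\beta U/\beta!$ and $c_\beta=r^{|\beta|}\beta!/|\beta|!^\kappa$, so that $\|U\|_r=\sum c_\beta\|U_\beta\|$. If $\beta=\beta_1+\dots+\beta_j$, then $\beta!/\prod\beta_i!\leq|\beta|!/\prod|\beta_i|!$. Therefore
\[
c_\beta\leq\Big(\frac{|\beta|!}{\prod|\beta_i|!}\Big)^{1-\kappa}\prod c_{\beta_i}.
\]
The multinomial coefficient is at least $1$, and at least $j!$ if all $\beta_i$ are nonzero. Comparing Taylor coefficients at $y=0$ gives, for $\beta\neq0$,
\[
F(U)_\beta=\sum_{j\geq1}\frac1{j!}\sum_{\substack{\beta_1+\dots+\beta_j=\beta\\ \beta_i\neq0}}D^jF(U)[U_{\beta_1},\dots,U_{\beta_j}].
\]
Thus $\|F(U)\|_r\leq\sum_{j\geq0}C_0^{j+1}j!^{1-\kappa}\Lambda^j$, which is finite because $\kappa>1$. In the same way,
\[
\|DF(U)W\|_r\leq\sum_{j\geq0}(j+1)C_0^{j+2}j!^{1-\kappa}\Lambda^j\,\|W\|_r .
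\]
Integration along the segment from $U$ to $U'$ gives the second bound.
\end{proof}

Consequently, analytic maps that commute with relabeling act continuously on the spaces $G_\rho$. No radius is lost and no smallness is needed.

\subsection{Lagrangian formulation}

We use three Hilbert spaces. The first is $\HH=\{v\in H^s(M;\R^d): v_d=0\text{ on }B\}$. The second is the subspace $\HH_+\subset\HH$ of functions whose trace on $S$ lies in $H^{s+1/2}(S)$, with the graph norm. The trace theorem gives
\begin{equation}\label{eq:plus}
\|X\|_{\HH_+}\leq C\|X\|_{\HH}+C\sum_i\|L_iX\|_{\HH}.
\end{equation}
The third is the space $\MM$ of $1$-forms $\mu\in H^{s-1}(M)$ such that $d\mu\in H^{s-1}(M)$ and the pull-back $\mu|_S$ lies in $H^{s-1/2}(S)$. On $\Omega$ we identify $1$-forms with vector fields. For $X\in\mathrm{id}+\HH_+$ and $v\in\HH$, the \emph{momentum form}
\[
m(X,v)=\sum_{i=1}^dv_i\,dX_i
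\]
belongs to $\MM$, since $dm=\sum dv_i\wedge dX_i$. We call $v\in\HH$ \emph{admissible} at $X$ if $v\circ X^{-1}$ is divergence-free.

Let $X\in\mathrm{id}+\HH$ be a configuration with $X|_S$ smooth, so that $\Omega=X(M)$ has smooth boundary. Let $P_\Omega$ be the orthogonal projection of $L^2(\Omega;\R^d)$ with kernel $\{\nabla q:q\in H^1(\Omega),\ q|_\Sigma=0\}$. Its range consists of the divergence-free fields tangent to $B$. For $\mu\in\MM$ and $v=u\circ X\in\HH$, define
\[
\V(X)\mu=(P_\Omega X_*\mu)\circ X,\qquad\Gamma(X,v)=-(\nabla q)\circ X,
\]
where $-\Delta q=\tr((\nabla u)^2)$ in $\Omega$, $q=0$ on $\Sigma$, and $\partial_dq=0$ on $B$. For admissible initial velocities, \eqref{eq:euler} is equivalent to
\begin{equation}\label{eq:lag}
\partial_tX=v,\qquad\partial_tv=\Gamma(X,v)+\V(X)(X^*f-g\,dX_d).
\end{equation}
Indeed, \eqref{eq:lag} implies $\partial_t\tr(Dv\,DX^{-1})=0$, so admissibility is preserved. Solutions with $f=0$ are called \emph{free}. The following facts are immediate from the definitions.
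\begin{itemize}
\item[(K1)] If $v$ is admissible, then $\V(X)m(X,v)=v$.
\item[(K2)] The forms $m(X,\V(X)\mu)-\mu$ and $m(X,\Gamma(X,v))$ are differentials of functions that vanish on $S$. The operator $\V(X)$ annihilates such differentials.
\item[(K3)] Along a free solution, $\partial_tm(X,v)=dq$ with $q=\frac12|v|^2-gX_d$ on $S$.
\end{itemize}
Property (K3) expresses the theorems of Kelvin and Bernoulli. For $q\in H^{s+1}(S)$ we put $\E(X)q=\V(X)d\widetilde q$, where $\widetilde q(\alpha)=q(\alpha')$. By (K2), any other extension of $q$ gives the same result.

\begin{lmm}\label{lem:analytic}
Let $X_0\in\mathrm{id}+\HH$ be a configuration with $X_0|_S$ smooth. For $X$ in an $\HH_+$-neighborhood of $X_0$, the map $(X,v,\mu)\mapsto\Gamma(X,v)+\V(X)\mu$ is the restriction of an analytic map from $(\mathrm{id}+\HH_+)\times\HH\times\MM$ to $\HH$, which is quadratic in $v$ and linear in $\mu$.
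\end{lmm}

\begin{proof}
The field $a=\Gamma(X,v)+\V(X)\mu$ lies in $H^{s-1}$, has $a_d=0$ on $B$, and solves
\begin{equation}\label{eq:divcurl}
\mathcal A(X)a:=\big(dm(X,a),\ m(X,a)|_S,\ \tr(Da\,DX^{-1})\big)=\big(d\mu,\ \mu|_S,\ \tr((Dv\,DX^{-1})^2)\big).
\end{equation}
We use the classical div-curl regularity theorem (see \cite{ABDG,CS}). On a smooth compact domain, suppose that $w$, $\dv w$, and $\operatorname{curl}w$ lie in $H^{s-1}$, and that on each boundary component the normal or the tangential trace of $w$ lies in $H^{s-1/2}$. Then $w\in H^s$, with the corresponding estimate. Applied to $a\circ X^{-1}$, this gives $a\in\HH$. It also shows that
\[
\mathcal A(X_0)\colon\HH\to H^{s-1}(M)\times H^{s-1/2}(S)\times H^{s-1}(M)
\]
has closed range.

This operator is injective. Indeed, a closed form with zero pull-back to $S$ is the differential of a function vanishing on $S$. So an element of the kernel is admissible and is zero by (K1) and (K2). Let $\mathcal R$ be a bounded left inverse of $\mathcal A(X_0)$. Since $H^{s-1}(M)$ and $H^{s-1/2}(S)$ are algebras, both $\mathcal A(X)$ and the right-hand side of \eqref{eq:divcurl} are analytic in $X\in\mathrm{id}+\HH_+$. For $X$ near $X_0$, one obtains $a$ by applying $(\mathcal R\mathcal A(X))^{-1}\mathcal R$ to that right-hand side.
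\end{proof}

The maps $\Gamma$, $\V$, $\E$, and $m$ commute with relabeling. Moreover, $X|_S$ is smooth if $\|X\|_r<\infty$. Hence Lemma~\ref{lem:comp} applies to these maps, for $X$ in a small $\HH_+$-ball and the other arguments in any bounded set.

\subsection{Existence and stability}

Let $\St_\rho$ be the set of pairs $Z=(X,v)$ such that $X$ is a configuration, $X-\mathrm{id}$ and $v$ lie in $G_\rho(\HH)$, the velocity $v$ is admissible, and
\[
\overline\omega\subset X(M\setminus\text{collar}).
\]
By the last condition, $X^*f$ vanishes on the collar whenever $f$ is supported in $\omega$. Thus $\|X^*f\|_r=\|X^*f\|_{\MM}$, and the controls need no Gevrey regularity.

We also allow the velocity to jump by $\V(X(t_i))\mu_i$ at finitely many times $t_i$. A solution with initial state $Z_0$ is then a fixed point of
\[
\mathcal TZ(t)=Z_0+\int_0^t\big(v,\ \Gamma(X,v)+\V(X)(X^*f-g\,dX_d)\big)\,dt'+\sum_{t_i<t}\big(0,\V(X(t_i))\mu_i\big).
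\]

\begin{lmm}\label{lem:picard}
Let $0<r<r_0<\rho$ and $\Lambda>0$, and let $\mathcal Z\subset\St_\rho$ be compact. There are $e_*>0$ and $C$ such that the following holds. Let $Z_0\in\St_\rho$ and $\mu_i\in G_\rho(\MM)$, and let $f$ be smooth and supported in $\omega$, with
\[
T+g+\int_0^T\|f\|_{C^{s+1}}\,dt+\sum_i\|\mu_i\|_{r_0}\leq\Lambda .
\]
If $\overline Z\in C([0,T];\mathcal Z)$ has residual $e=\sup_t\|\mathcal T\overline Z-\overline Z\|_{r_0}\leq e_*$, then there is a solution $Z\colon[0,T]\to\St_r$ with $\sup_t\|Z-\overline Z\|_r\leq Ce$. Solutions that are piecewise continuous in $\St_r$ are unique.
\end{lmm}

\begin{proof}
Choose $b>1$ with $b\kappa<2$, and radii $r_j\downarrow r$ with $r_j-r_{j+1}=c(j+1)^{-b}$. By \eqref{eq:loss} and \eqref{eq:plus}, the $\HH_+$-based norm of radius $r_{j+1}$ is at most $\lambda_j^2$ times the $\HH$-based norm of radius $r_j$, where $\lambda_j=C(j+1)^{b\kappa/2}\geq1$. Let $Z^0=\overline Z$ and $Z^{j+1}=\mathcal TZ^j$. With $\HH$-based norms, set
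\[
e_j(t)=\lambda_j\|X^{j+1}-X^j\|_{r_j}+\|v^{j+1}-v^j\|_{r_j}.
\]

Suppose that $\sum_{i\leq j}\lambda_i\sup_te_i$ is at most a small constant $c_0$ determined by $\mathcal Z$. Then $Z^j$ and $Z^{j+1}$ are within $c_0$ of $\overline Z$ in the $\HH_+\times\HH$-based norm of radius $r_{j+1}$. So Lemmas~\ref{lem:comp} and~\ref{lem:analytic} apply with uniform constants. The forms $X^*f$ vanish on the collar and are Lipschitz in $X\in\mathrm{id}+\HH$, with constant $C\|f\|_{C^{s+1}}$. We obtain
\begin{equation}\label{eq:rec}
e_{j+1}(t)\leq C\lambda_j\int_{[0,t)}e_j\,d\nu,\qquad \nu=(1+\|f\|_{C^{s+1}})\,dt+\sum_i\|\mu_i\|_{r_0}\delta_{t_i}.
\end{equation}
Now $\int_{[0,t)}\nu([0,t'))^j\,d\nu(t')\leq\nu([0,t))^{j+1}/(j+1)$. Therefore
\[
\sup_te_j\leq C^{j+1}j!^{\,b\kappa/2-1}\,e .
\]
Since $b\kappa<2$, it follows that $\sum_j\lambda_j\sup_te_j\leq Ce$. For small $e_*$ this closes the induction, and the iterates converge to a fixed point. Its velocity is admissible, because $v_0$ and the jumps are.

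Finally, let two solutions agree up to some time. For a short time afterwards, their difference satisfies \eqref{eq:rec} for every $j$, with smaller radii. Hence it vanishes.
\end{proof}

Taking $\overline Z$ constant and $T$ small gives local existence. Taking for $\overline Z$ a solution gives continuous dependence on the initial state, on the whole interval of existence. In both cases the loss of radius is arbitrarily small.

\section{Finite-dimensional and physically localized impulses}\label{sec:local}

\subsection{Transitions}

\begin{dfntn}
Let $Z,Z'\in\St_\rho$, and let $\C$ be a set of configurations. We write $Z\lto Z'$ \emph{near} $\C$, and speak of a \emph{transition}, if the following holds for every $r<\rho$. There are times $\delta_j\to0$, controls $f_j\in C_c^\infty((0,\delta_j);\F)$, and solutions $Z_j=(X_j,v_j)\in C([0,\delta_j];\St_r)$ of \eqref{eq:lag} such that
\[
Z_j(0)=Z,\qquad Z_j(\delta_j)\to Z'\ \text{ in }\St_r,\qquad\sup_t\dist_{H^s}(X_j(t),\C)\to0 .
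\]
A \emph{schedule} in $\St_\rho$ is a finite chain of transitions and arcs of free solutions, each starting where the previous one ends. Its \emph{length} is the total duration of its free arcs.
\end{dfntn}

\begin{lmm}\label{lem:schedule}
\emph{(i)} Let a schedule in $\St_\rho$ be given, and let $r<\rho$. Its transitions can be replaced by $\F$-valued controls of arbitrarily short duration, so that the resulting solution of \eqref{eq:lag} has the following properties. It is arbitrarily close in $\St_r$ to the given free arcs and to the given end state. During a transition near $\C$, its configuration is arbitrarily close to $\C$.

\emph{(ii)} Let $Z,Z'\in\St_\rho$. Suppose that for each $r<\rho$ there are schedules in $\St_r$ that start at $Z$, whose lengths tend to zero, whose end states tend to $Z'$ in $\St_r$, and whose configurations approach $\C$. Then $Z\lto Z'$ near $\C$.
\end{lmm}

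\begin{proof}
For (i) we use induction on the number of pieces. Take $r<r'<\rho$, and realize all pieces but the first by a solution in $\St_{r'}$. By Lemma~\ref{lem:picard}, the same control applied to a nearby initial state in $\St_{r'}$ gives a nearby solution in $\St_r$. The first piece supplies such a state. Part (ii) follows from (i) and a diagonal argument.
\end{proof}

In (ii), the configurations of a schedule include the sets attached to its transitions.

For $(X,0)\in\St_\rho$, let $\K(X)$ be the set of admissible $w\in G_\rho(\HH)$ such that $(X,v)\lto(X,v+w)$ near $\{X\}$ for all $(X,v)\in\St_\rho$. Its elements are the \emph{available impulses}. By Lemma~\ref{lem:schedule}, the set $\K(X)$ is closed and stable under addition. Every statement on $\K(X)$ below is proved for all $\rho>0$. It can therefore be used again after the radius has been reduced, as Lemma~\ref{lem:schedule}(ii) requires.

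\begin{lmm}\label{lem:scaling}
Let $(X,v),(X,w)\in\St_\rho$ and $r<\rho$. For small $\eps>0$, the free solution $(X_\eps,v_\eps)$ issued from $(X,v+\eps^{-1}w)$ exists in $\St_r$ on $[0,\eps^2]$. As $\eps\to0$, one has $(X_\eps,\eps v_\eps)\to(X,w)$ in $\St_r$, uniformly on this interval. Moreover, in $G_r(\HH)$,
\[
\eps^{-1}(X_\eps(\eps^2)-X)\to w,\qquad v_\eps(\eps^2)-\eps^{-1}w\to v+\Gamma(X,w).
\]
\end{lmm}

\begin{proof}
In the time variable $t/\eps$, the initial velocity is $w+\eps v$, gravity is $\eps^2g$, and the interval is $[0,\eps]$. Lemma~\ref{lem:picard} with $\overline Z\equiv(X,w)$ gives existence and the first limit. The other two limits follow by integrating \eqref{eq:lag} over $[0,\eps^2]$, since $\Gamma(X_\eps,v_\eps)=\eps^{-2}\Gamma(X_\eps,\eps v_\eps)$.
\end{proof}

\subsection{Profiles whose derivatives span a dense space}

Let $\mathcal D$ be the separable Fr\'echet space of smooth real functions on $\R^d$ supported in $\overline Q$.

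\begin{lmm}\label{lem:cyclic}
There are $h_0,\dots,h_d\in\mathcal D$ whose partial derivatives of all orders span a dense subspace of $\mathcal D$.
\end{lmm}

\begin{proof}
Let $O\subset\mathcal D$ be open and nonempty. The tuples in $\mathcal D^{d+1}$ for which this span meets $O$ form an open set. By Baire's theorem it suffices to show that this set is dense. So let $h_0,\dots,h_d\in\mathcal D$ be arbitrary, and pick $h_{d+1}\in O$.

\emph{Step 1. A common generator.} We claim that there are $w\in\mathcal D$ and real polynomials $p_0,\dots,p_{d+1}$ such that each $p_i(\partial)w$ is as close to $h_i$ as we wish. After a slight dilation, all $h_i$ are supported in a smaller concentric cube $Q'$. Choose coordinates in which $Q'=[0,2\pi]^d$. Fix a mollifier $\vartheta$ such that $Q'+\supp\vartheta\subset Q$ and each $\vartheta*h_i$ is close to $h_i$. Convolution with $\vartheta$ is continuous from $L^1(Q')$ to $\mathcal D$. Hence $h_i$ is close to $\vartheta*(\mathbb I_{Q'}T_i)$ for some real trigonometric polynomials $T_i$, of degree at most $N$ in each variable.

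The function $(1-\cos x)^N$ vanishes to order $2N$ at $0$ and $2\pi$. So its derivatives of order at most $2N$ commute with multiplication by $\mathbb I_{[0,2\pi]}$. Its Fourier coefficients of index $|j|\leq N$ are nonzero. By Vandermonde's determinant, these $2N+1$ derivatives span all trigonometric polynomials of degree at most $N$. Taking tensor products, we find
\[
\mathbb I_{Q'}T_i=p_i(\partial)w_0,\qquad w_0=\mathbb I_{Q'}\prod_{j=1}^d(1-\cos x_j)^N .
\]
The claim holds with $w=\vartheta*w_0$.

\emph{Step 2. Elimination.} Generic $d+1$ polynomials in $d$ variables have no common complex zero, because their resultant does not vanish. After a small real perturbation of the coefficients, this holds for $p_0,\dots,p_d$. By Hilbert's Nullstellensatz, $\sum_{i\leq d}q_ip_i=1$ for some polynomials $q_i$, which can be taken real. Thus the span of the derivatives of $p_0(\partial)w,\dots,p_d(\partial)w$ contains $w$. It therefore contains $p_{d+1}(\partial)w\in O$.
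\end{proof}

\subsection{Arbitrary impulses in \texorpdfstring{$Q$}{Q}}

\begin{prpstn}\label{prop:local}
Let $(X,0)\in\St_\rho$. If $\mu\in\MM$ has compact support in $X^{-1}(Q)$, then $\V(X)\mu\in\K(X)$.
\end{prpstn}

\begin{proof}
Let $\F_\infty$ be the set of $f\in C_c^\infty(\omega;\R^d)$ such that all real multiples of $\V(X)X^*f=(P_\Omega f)\circ X$ lie in $\K(X)$, for all $\rho$ and all $(X,0)\in\St_\rho$. This is a closed linear subspace.

\emph{Step 1. The inclusion $\F\subset\F_\infty$.} Let $f\in\F$, and let $\theta$ be a smooth function that is zero near $0$ and one near $1$. Use the control $\delta^{-1}\theta'(t/\delta)f$ on $[0,\delta]$. The curve $\overline Z(t)=(X,v+\theta(t/\delta)\V(X)X^*f)$ has residual $O(\delta)$, so Lemma~\ref{lem:picard} applies.

\emph{Step 2. Quadratic terms.} Let $\xi\in\F_\infty$ be divergence-free, so that $P_\Omega\xi=\xi$. Starting from $(X,v)$, apply the impulse $\eps^{-1}\xi\circ X$, follow the free solution for a time $\eps^2$, and apply the impulse $-\eps^{-1}\xi\circ X_\eps(\eps^2)$. By Lemma~\ref{lem:scaling},
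\[
\eps^{-1}\big(\xi\circ X_\eps(\eps^2)-\xi\circ X\big)\to((\xi\cdot\nabla)\xi)\circ X
\]
in $H^s$. The convergence also holds in $G_r(\HH)$, since these functions vanish on the collar. The final velocity therefore tends to
\[
v+\Gamma(X,\xi\circ X)-((\xi\cdot\nabla)\xi)\circ X=v-\big(P_\Omega(\xi\cdot\nabla)\xi\big)\circ X .
\]
By Lemma~\ref{lem:schedule}(ii), we get $-(P_\Omega(\xi\cdot\nabla)\xi)\circ X\in\K(X)$.

Now let $\zeta\in\F_\infty$ be divergence-free and $c\in\R$. Take $\xi=\lambda^{-1}\zeta_i+\lambda c\zeta$, add the impulse produced by $\lambda^{-2}(\zeta_i\cdot\nabla)\zeta_i\in\F$, and let $\lambda\to0$. This gives
\begin{equation}\label{eq:bracket}
(\zeta_i\cdot\nabla)\zeta+(\zeta\cdot\nabla)\zeta_i\in\F_\infty .
\end{equation}
If $\zeta$ is supported in $\overline Q$, then by linearity $\zeta_i$ may be replaced here by any divergence-free affine field.

\emph{Step 3. Saturation.} Constant fields in \eqref{eq:bracket} show that $\partial_j\zeta\in\F_\infty$ for every such $\zeta$. By Lemma~\ref{lem:cyclic},
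\begin{equation}\label{eq:elem}
\partial_l\varphi\,e_j-\partial_j\varphi\,e_l\in\F_\infty\qquad\text{for all }\varphi\in\mathcal D,\ j\neq l .
\end{equation}
By the Poincar\'e lemma with compact supports, $\F_\infty$ contains every divergence-free $\zeta\in C_c^\infty(Q;\R^d)$. For a traceless matrix $A$, the field $(Ax\cdot\nabla)\zeta-A\zeta$ is again divergence-free. On the other hand, \eqref{eq:bracket} gives $(Ax\cdot\nabla)\zeta+A\zeta\in\F_\infty$. Hence $A\zeta\in\F_\infty$ for traceless $A$, and thus for all $A$.

Applying this to \eqref{eq:elem} yields $\partial_l\varphi\,e_i\in\F_\infty$ for all $i,l$ and all $\varphi\in C_c^\infty(Q)$. These fields span the elements of $C_c^\infty(Q;\R^d)$ of integral zero. Together with the fields $h\,e_j$, we obtain $C_c^\infty(Q;\R^d)\subset\F_\infty$.

\emph{Step 4. Rough forms.} The field $X_*\mu$ and its curl lie in $H^{s-1}$ and have compact support in $Q$. Its mollifications $f_j$ therefore satisfy $X^*f_j\to\mu$ in $\MM$. All these forms vanish on the collar, and $\K(X)$ is closed.
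\end{proof}

\section{Impulses on the free surface}\label{sec:surface}

Let $(X,0)\in\St_\rho$, and let $J\in G_\rho(S)$ be the area element of $X|_S$. For a $1$-form $\mu$, we denote by
\[
\N(X)\mu=J\,(n\circ X)\cdot(\V(X)\mu)|_S
\]
the flux density that $\mu$ induces through the surface. It has mean zero on $S$.

\subsection{Runge approximation in a Gevrey class}

The stability result of Section~\ref{sec:cauchy} requires approximation in the topology of $G_\rho(S)$. Density in Sobolev spaces would not be enough.

\begin{lmm}\label{lem:runge}
The functions $\N(X)X^*f$ with $f\in C_c^\infty(Q;\R^d)$ are dense among the functions of mean zero in $G_\rho(S)$.
\end{lmm}

\begin{proof}
\emph{Step 1. Extension to $L^2$.} Let $\mathsf a=|\det DX|\,DX^{-1}DX^{-\top}$, and identify a form $\mu\in L^2(M)$ with the vector of its components. There is a unique $q\in H^1(M)$ vanishing on $S$ such that the integral
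\[
\int_M\mathsf a(\mu-\nabla q)\cdot\nabla\varphi\,d\alpha,\qquad\varphi\in H^1(M),
\]
is zero whenever $\varphi|_S=0$. For general $\varphi$, this integral equals $\langle\N(X)\mu,\varphi|_S\rangle$. By the Lax--Milgram theorem, $(X,\mu)\mapsto\N(X)\mu$ is analytic from $(\mathrm{id}+\HH)\times L^2$ to $H^{-1/2}(S)$. It commutes with relabeling. By Lemma~\ref{lem:comp},
\begin{equation}\label{eq:Ncont}
\N(X)\colon G_\rho(L^2)\to G_\rho(S)\quad\text{is continuous}.
\end{equation}

The same holds for every thinner collar, and $G_\rho(S)$ does not depend on the collar. A compact set $K\subset M$ is disjoint from a sufficiently thin collar. Hence $\N(X)$ also maps the $L^2$ forms supported in $K$ continuously into $G_\rho(S)$.

\emph{Step 2. Unique continuation.} Let $\ell$ be a continuous linear functional on $G_\rho(S)$ that annihilates the functions in the statement. By Step 1, there is $\psi\in L^2_{\rm loc}(\Omega;\R^d)$ such that
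\[
\ell(\N(X)X^*f)=\int_\Omega\psi\cdot f\,dx
\]
for all compactly supported $f\in L^2(\Omega;\R^d)$. If $f$ is the gradient of a test function, then $P_\Omega f=0$. If $f$ is a divergence-free test field, then $P_\Omega f=f$. In both cases there is no flux through $\Sigma$. Hence $\psi$ is divergence-free and curl-free, and therefore harmonic. Since $\psi=0$ in $Q$, it vanishes in $\Omega$.

So $\ell\circ\N(X)$ vanishes on compactly supported $L^2$ forms. Multiplication by a function of $\alpha_d$ commutes with relabeling. By dominated convergence, every element of $G_\rho(L^2)$ is thus a limit in $G_\rho(L^2)$ of compactly supported forms. By \eqref{eq:Ncont}, $\ell\circ\N(X)=0$ on $G_\rho(L^2)$.

\emph{Step 3. The range of \eqref{eq:Ncont}.} Let $b\in G_\rho(S)$ have mean zero. Take a smooth function $\theta(\alpha_d)$ with $\theta(1)=1$, supported in the interior of $\{\chi=1\}$ relative to $[0,1]$. The field
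\[
W=\big(-\theta'\,\nabla_{\alpha'}\Delta_{\alpha'}^{-1}b,\ \theta\,b\big)
\]
is divergence-free on $M$, vanishes near $B$, and has $W_d=b$ on $S$. On its support the relabelings are translations, so $\mu=\mathsf a^{-1}W$ belongs to $G_\rho(L^2)$ by Lemma~\ref{lem:comp}. For this form, Step 1 gives $q=0$ and $\N(X)\mu=b$. Therefore $\ell(b)=0$, and the Hahn--Banach theorem completes the proof.
\end{proof}

\subsection{Radiation pressure}

\begin{prpstn}\label{prop:surface}
One has $\E(X)q\in\K(X)$ for every $q\in G_\rho(S)$. In particular, $\V(X)\mu\in\K(X)$ for every exact form $\mu\in G_\rho(\MM)$.
\end{prpstn}

\begin{proof}
\emph{Step 1. One pulse.} Let $f\in C_c^\infty(Q;\R^d)$, $\mu=X^*f$, and $w=\V(X)\mu$. Starting from $(X,v)$, apply the impulse $\eps^{-1}w$ and follow the free solution for a time $\eps^2$. Write $X'=X_\eps(\eps^2)$. Then apply the impulse $-\eps^{-1}\V(X')\mu$, with the same form $\mu$. For small $\eps$, both impulses are available by Proposition~\ref{prop:local}.

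Let $v'$ be the final velocity. In the momentum form, the terms $\pm\eps^{-1}\mu$ cancel exactly. By (K2) and (K3), the difference $m(X',v')-m(X,v)$ is the differential of a function whose trace on $S$ is
\[
q_\eps=\int_0^{\eps^2}\Big(\frac12|v_\eps|^2-gX_{\eps,d}\Big)\Big|_S\,dt .
\]
Lemma~\ref{lem:scaling} shows that $q_\eps\to\frac12|w|^2|_S$ in $G_r(S)$ for every $r<\rho$. By (K1),
\[
v'=\V(X')m(X,v)+\E(X')q_\eps\to v+\E(X)\big(\tfrac12|w|^2|_S\big).
\]
Since $\mu|_S=0$, property (K2) shows that $w$ is normal to the surface. Lemma~\ref{lem:schedule}(ii) now gives
\begin{equation}\label{eq:square}
\E(X)\frac{b^2}{2J^2}\in\K(X)
\end{equation}
for $b=\N(X)X^*f$. By Lemma~\ref{lem:runge} and the closedness of $\K(X)$, the same holds for every $b\in G_\rho(S)$ of mean zero.

\emph{Step 2. Two pulses.} Given $q$, choose a constant $c$ with $q+c>0$ and set $H=J\sqrt{2(q+c)}$. Let $\sigma(\alpha_1)=H$ if $d=2$, and $\sigma(\alpha_1)=\int_0^{2\pi}H\,d\alpha_2$ if $d=3$. Define
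\[
\theta(\alpha_1)=2\pi\int_0^{\alpha_1}\sigma\Big/\int_0^{2\pi}\sigma,\qquad b_1=H\cos\theta,\qquad b_2=H\sin\theta .
\]
The functions $b_1,b_2$ are periodic and lie in $G_\rho(S)$ by Lemma~\ref{lem:comp}. They have mean zero, because $\sigma e^{i\theta}$ is a constant multiple of $(e^{i\theta})'$. Moreover,
\[
\frac{b_1^2+b_2^2}{2J^2}=q+c .
\]
Since $\E(X)c=0$, adding the two impulses \eqref{eq:square} gives $\E(X)q\in\K(X)$.

Finally, if $\mu\in G_\rho(\MM)$ is exact, the trace $q$ of a primitive lies in $G_\rho(S)$, and $\V(X)\mu=\E(X)q$.
\end{proof}

\section{Potential flows and conclusion of Theorem \ref{thm:main}}\label{sec:conclusion}

\subsection{Reference paths}

A configuration $X$ is called \emph{regular} if it is smooth, Gevrey of order $\kappa_0$ near $S$, and satisfies $\overline\omega\subset X(M)$.

\begin{dfntn}
A \emph{reference path} is a smooth family of regular configurations $\oX(\tau)$, $\tau\in[0,1]$, with the following properties. In a fixed neighborhood of $S$, the maps $\partial_\tau^j\oX$ with $j\leq3$ are Gevrey of order $\kappa_0$, uniformly in $\tau$. The velocity $\partial_\tau\oX$ is admissible, and
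\begin{equation}\label{eq:ref}
m(\oX,\partial_\tau\oX)=\oX^*\overline f+\text{an exact form}
\end{equation}
for some smooth field $\overline f(x,\tau)$ supported in a fixed compact subset of $Q$.
\end{dfntn}

This notion is invariant under smooth changes of time, including reversal. We may therefore assume that $\partial_\tau\oX$ and $\overline f$ vanish at both ends. Given finitely many reference paths, we always take the collar so thin that it lies in their Gevrey neighborhoods and that its images avoid $\overline\omega$. Since $\kappa_0<\kappa$, each $(\oX,\partial_\tau\oX)$ is then a $C^1$ curve in $\St_\rho$, for every $\rho$.

Reference paths are obtained as follows. Let $(\Omega_\tau)$ be a deformation and let $\overline f$ be as above. A Neumann problem determines the divergence-free field $\overline u=\overline f+\nabla\phi$ on $\Omega_\tau$ that is tangent to $B$ and whose normal component on $\Sigma_\tau$ is the normal velocity of $\Sigma_\tau$. This problem is solvable because the volume is constant. Let $\Phi_\tau\colon\overline{\Omega_0}\to\overline{\Omega_\tau}$ be the flow of $\overline u$.

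\begin{lmm}\label{lem:ref}
If $X$ is regular and $X(M)=\Omega_0$, then $\tau\mapsto\Phi_\tau\circ X$ is a $C^\infty$ limit of reference paths that start at $X$.
\end{lmm}

\begin{proof}
For small $\gamma\geq0$, let $\Omega_\tau^\gamma\supset\Omega_\tau$ be bounded by $B$ and by the surface parallel to $\Sigma_\tau$ for which $|\Omega^\gamma_\tau|=|\Omega_\tau|+\gamma$. These domains depend smoothly on $(\gamma,\tau)$. So do the corresponding fields $\overline u^\gamma=\overline f+\nabla\phi^\gamma$ and their flows $\Phi^\gamma_\tau$. Thus $\Phi^\gamma_\tau\circ X\to\Phi_\tau\circ X$ in $C^\infty$ as $\gamma\to0$. Each of these paths has admissible velocity and satisfies \eqref{eq:ref}.

For small $\gamma>0$, the set $\Phi^\gamma_\tau(\Omega_0)$ contains $\overline\omega$. The surface $\Phi^\gamma_\tau(\Sigma_0)$ is a compact subset of the open set $\Omega^\gamma_\tau\setminus\overline\omega$. There $\overline u^\gamma$ and its $\tau$-derivatives are harmonic, so they extend holomorphically to complex neighborhoods of uniform size. Hence $\Phi^\gamma_\tau$ is holomorphic in a fixed complex neighborhood of $\Sigma_0$ and smooth in $\tau$. Composition with such maps preserves the Gevrey class.
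\end{proof}

\subsection{Transport of the momentum form}

\begin{prpstn}\label{prop:transport}
Let $\oX$ be a reference path and $\mu\in G_\rho(\MM)$. Then
\[
\big(\oX(0),\V(\oX(0))\mu\big)\lto\big(\oX(1),\V(\oX(1))\mu\big)\quad\text{near }\oX([0,1]).
\]
\end{prpstn}

\begin{proof}
Let $\overline v=\partial_\tau\oX$ and $\overline\mu=m(\oX,\partial_\tau\overline v)$. The field $\partial_\tau\overline v-\Gamma(\oX,\overline v)$ is admissible, and $\overline\mu=\partial_\tau m(\oX,\overline v)-\frac12d|\overline v|^2$. By (K1), (K2), and \eqref{eq:ref},
\begin{equation}\label{eq:refeq}
\partial_\tau\overline v=\Gamma(\oX,\overline v)+\V(\oX)\overline\mu,\qquad\overline\mu=\partial_\tau(\oX^*\overline f)+\text{an exact form}.
\end{equation}
Put $\tau_i=i/N$ and $\mu_i=\int_{\tau_i}^{\tau_{i+1}}\overline\mu\,d\tau$ for $0\leq i<N$.

Consider on $[0,1]$ the problem with $f=0$, gravity $\delta^2g$, initial state $(\oX(0),\delta\V(\oX(0))\mu)$, and jumps given by $\mu_i$ at the times $\tau_i$. By \eqref{eq:refeq} and the convergence of Riemann sums, the residual of $(\oX,\overline v)$ tends to zero as $\delta\to0$ and $N\to\infty$. For any $r<\rho$, Lemma~\ref{lem:picard} gives solutions in $\St_r$ whose configurations $X(\tau)$ converge uniformly to $\oX(\tau)$.

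In the time $t=\delta\tau$, these are piecewise free solutions on $[0,\delta]$ with gravity $g$, the prescribed initial state, and jumps $\delta^{-1}\V(X(\tau_i))\mu_i$. Up to an exact form,
\[
\mu_i=(\oX^*\overline f)(\tau_{i+1})-(\oX^*\overline f)(\tau_i).
\]
The right-hand side has compact support in $X(\tau_i)^{-1}(Q)$ when $\delta$ is small and $N$ is large. By Propositions~\ref{prop:local} and~\ref{prop:surface}, all jumps are available impulses. We thus have a schedule of length $\delta$.

The sum $\sum_i\mu_i$ is exact, since $\overline f$ vanishes at both ends. By (K2) and (K3), the final momentum form differs from $\mu$ by an exact element of $G_r(\MM)$. One more impulse from Proposition~\ref{prop:surface} leads to the state $(X(1),\V(X(1))\mu)$. It converges to the desired state, and Lemma~\ref{lem:schedule}(ii) applies.
\end{proof}

\begin{prpstn}\label{prop:interior}
Let $X$ be regular, $\Omega=X(M)$, $F\in C_c^\infty(\Omega;\R^d)$, and $\eps>0$. If the collar is thin enough, then for all $(X,v)\in\St_\rho$,
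\[
(X,v)\lto\big(X,\ v+(P_\Omega F)\circ X\big)
\]
near a compact set of smooth configurations whose surfaces $\Sigma'$ satisfy $\dist_k(\Sigma',\Sigma)<\eps$.
\end{prpstn}

\begin{proof}
We use the constant deformation $\Omega_\tau=\Omega$ and argue as in \cite{Co}. For $f\in C_c^\infty(Q;\R^d)$, let $u_f=f+\nabla\phi$ be divergence-free and tangent to $\partial\Omega$. We claim that for each $x\in\Omega$ the map $f\mapsto u_f(x)$ is onto $\R^d$.

For $x\in Q$, it suffices to take divergence-free $f$. For $x\notin Q$, suppose that $e\cdot u_f(x)=0$ for all $f$, and let $\mathcal G$ be the Neumann function of $\Omega$. Then $y\mapsto e\cdot\nabla_x\mathcal G(x,y)$ is constant in $Q$. It is harmonic in the connected set $\Omega\setminus\{x\}$, so it is constant there. Its dipole singularity at $x$ forces $e=0$. This proves the claim.

Given $x\in\Omega$, choose a smooth curve $c$ in $\Omega$ from $x$ to a point of $Q$. A partition of unity in $\tau$ gives $\overline f$ with $u_{\overline f(\tau)}(c(\tau))=c'(\tau)$. The associated flow preserves $\Sigma$ and carries $x$ into $Q$. By Lemma~\ref{lem:ref}, there is a reference path starting at $X$ that carries a neighborhood of this particle into $Q$, and whose surfaces stay $\eps$-close to $\Sigma$.

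Finitely many such neighborhoods cover $\supp F$. So we can write $F=\sum F_i$, with reference paths $\oX_i$ such that $X^*F_i$ has compact support in $\oX_i(1)^{-1}(Q)$. Fix the collar accordingly, and let $\mu=m(X,v)$. Propositions~\ref{prop:transport} and~\ref{prop:local} give
\[
(X,v)\lto\big(\oX_i(1),\V(\oX_i(1))\mu\big)\lto\big(\oX_i(1),\V(\oX_i(1))(\mu+X^*F_i)\big)\lto\big(X,v+\V(X)X^*F_i\big),
\]
where the last transition follows the reversed path. Doing this for each $i$ in turn proves the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $X_0$ be a regular configuration with $X_0(M)=\Omega_0$ such that $v_0=u_0\circ X_0$ is Gevrey of order $\kappa_0$ near $S$. Set $\mu_0=m(X_0,v_0)$.

\emph{Step 1. The surface.} Apply Lemma~\ref{lem:ref} to the given deformation, with $\overline f=0$. We obtain a reference path $\oX$ from $X_0$ to a regular configuration $X_1$. The domain $\Omega'=X_1(M)$ can be taken arbitrarily close to $\Omega_1$ in $C^\infty$. The extension of $u_1$ is tangent to $B$, and its divergence vanishes on $\Omega_1$. By elliptic estimates we can therefore arrange that
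\begin{equation}\label{eq:close}
\dist_k(X_1(S),\Sigma_1)<\eps/2,\qquad\|P_{\Omega'}u_1-u_1\|_{L^2(\Omega')}+\|P_{\Omega'}u_1-u_1\|_{C^k(\Omega')}<\eps/4 .
\end{equation}

\emph{Step 2. The velocity.} Let $w=P_{\Omega'}(X_1)_*\mu_0$. Choose $F\in C_c^\infty(\Omega';\R^d)$ with $\|F-(u_1-w)\|_{L^2(\Omega')}<\eps/4$. Since $P_{\Omega'}$ is an orthogonal projection, the field $u'=w+P_{\Omega'}F$ satisfies $\|u'-u_1\|_{L^2(\Omega')}<\eps/2$.

\emph{Step 3. The control.} Now fix a collar that is thin enough for $v_0$, for $\oX$, and for Proposition~\ref{prop:interior} applied to $(X_1,F)$. Take $\rho=1$. By Propositions~\ref{prop:transport} and~\ref{prop:interior},
\[
(X_0,v_0)\lto(X_1,w\circ X_1)\lto(X_1,u'\circ X_1).
\]
The two inequalities of the theorem are open conditions on $(X,v)\in H^s\times H^s$, and they hold at the last state. By Lemma~\ref{lem:picard}, the free solution issued from that state exists and satisfies them on some interval $[0,T_0]$.

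For $T\leq T_0$, append its arc of duration $T$ to the two transitions. Lemma~\ref{lem:schedule}(i) gives an $\F$-valued control and a solution on an interval slightly longer than $[0,T]$. At time $T$ this solution is close to a point of the free arc, so it satisfies both inequalities. It is classical, because $X\in C^2([0,T];H^s)$.\qed

\appendix

\section{Proof of Theorem \ref{thm:track}}

Choose $X_0$, $\oX$, $X_1$, and $\Omega'$ as in the proof of Theorem~\ref{thm:main}. In addition to \eqref{eq:close}, we require that $\supp F_1\subset\Omega'$ and that $\dist_k(\oX(\tau)(S),\Sigma_\tau)<\eps/2$ for all $\tau$. Two smooth extensions of $u_1$ agree to infinite order on $\Sigma_1$, so we may use one of the form $\nabla\phi_1+F_1$. Fix a collar that is thin enough for $v_0$, for $\oX$, and for Proposition~\ref{prop:interior} applied to $(X_0,-F_0)$ and $(X_1,F_1)$. In that proposition we prescribe a tolerance much smaller than $\eps$.

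\emph{Step 1. Stopping the fluid.} Proposition~\ref{prop:interior} removes $P_{\Omega_0}F_0$ from the initial velocity. The remaining momentum form is exact, and Proposition~\ref{prop:surface} removes it. Hence $(X_0,v_0)\lto(X_0,0)$, with surfaces close to $\Sigma_0$.

\emph{Step 2. Creating the target velocity.} One has
\[
(P_{\Omega'}u_1)\circ X_1=(P_{\Omega'}F_1)\circ X_1+\E(X_1)\big(\phi_1\circ X_1|_S\big).
\]
Replace $\phi_1\circ X_1|_S$ by a trigonometric polynomial that is close to it in $H^{s+1}(S)$. Propositions~\ref{prop:interior} and~\ref{prop:surface} then give a transition $(X_1,0)\lto Z_1=(X_1,u'\circ X_1)$. Its surfaces are close to $X_1(S)$, and $\|u'-u_1\|_{C^k(\Omega')}<\eps/2$. Choose $\sigma\in(0,T)$ so small that the free solution issued from $Z_1$ exists and stays close to $Z_1$ on $[0,\sigma]$, and that $\Sigma_\tau$ varies little over intervals of length $2\sigma/T$.

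\emph{Step 3. Following the deformation.} Choose a smooth increasing bijection $\theta\colon[0,T-\sigma]\to[0,1]$ with $|\theta(t)-t/T|\leq2\sigma/T$ and with $\theta'=0$ at both ends. Then $Y=\oX\circ\theta$ is a reference path on $[0,T-\sigma]$ with $\overline f=0$. By \eqref{eq:refeq},
\[
\partial_t^2Y=\Gamma(Y,\partial_tY)+\V(Y)(\mu-g\,dY_d),
\]
where $\mu=m(Y,\partial_t^2Y)+g\,dY_d$ is exact.

Divide $[0,T-\sigma]$ into $N$ equal intervals $[t_i,t_{i+1}]$, and put $\mu_i=\int_{t_i}^{t_{i+1}}\mu\,dt$. Consider the piecewise free solution issued from $(X_0,0)$ with jumps given by $\mu_i$ at the times $t_i$. By Lemma~\ref{lem:picard}, it converges uniformly to $(Y,\partial_tY)$ in $\St_r$ as $N\to\infty$, for any $r<\rho$. Its jumps are available by Proposition~\ref{prop:surface}. We thus have schedules of length $T-\sigma$ that follow $Y$ and end arbitrarily close to $(X_1,0)$.

\emph{Step 4. Concatenation.} We choose the controls in reverse order, increasing the radius at each stage. First realize the transition of Step 2 and the free arc of duration $\sigma$ by Lemma~\ref{lem:schedule}(i). By Lemma~\ref{lem:picard}, this control works for all states near $(X_1,0)$. Next choose $N$ large and realize the schedule of Step 3. The combined control works for all states near $(X_0,0)$. Finally realize the transition of Step 1.

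The total duration exceeds $T$ by an arbitrarily small amount, which we remove from the last free arc. The time shifts introduced by the transitions are arbitrarily small as well. Hence $\dist_k(\Sigma(t),\Sigma_{t/T})<\eps$ on $[0,T]$, and the velocity at time $T$ is $\eps$-close to $u_1$ in $C^k$.\qed

\end{document}
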